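\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\ee}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\RSet}{\mathtt{R}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}

\title{Dropping the Epsilon:\\Optimal Ratio and Optimal Query Complexity\\in Submodular Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The greedy algorithm maximizes a monotone submodular function subject to a cardinality constraint $k$ up to a ratio of $1-(1-1/k)^k > 1-1/e$, using $nk$ value oracle queries on a ground set of size $n$. The known linear-query algorithms give up an $\ee$ in this ratio, and their cost grows as $\ee$ shrinks.

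Our main result determines the randomized query complexity of this problem up to a constant factor. We give a simple algorithm that attains the exact ratio of the greedy algorithm, in expectation, with at most $7n$ queries. We also prove that $\Omega(n)$ queries are necessary for every constant ratio and every $k$ up to a constant fraction of $n$, even for additive functions. For general $k$, the previous upper and lower bounds both missed $n$ by logarithmic factors.

For a general matroid constraint of rank $k$, we obtain a ratio strictly larger than $1-1/e$ with $n \cdot k^{O(1)} \log n$ value and independence oracle queries. The previously published bounds for reaching $1-1/e$ are at least quadratic in $n$.
\end{abstract}

\section{Introduction}

Maximizing a monotone submodular function under a cardinality or matroid constraint is a basic problem of combinatorial optimization, with applications in machine learning, social networks and economics. Its approximability is well understood. The greedy algorithm achieves $1-1/e$ for a cardinality constraint~\cite{NWF78}, and the continuous greedy algorithm achieves the same ratio for a matroid constraint~\cite{CCPV11}. A better constant requires exponentially many queries~\cite{NW78}.

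What does the optimal ratio cost? The usual measure is the number of queries to a \emph{value oracle}, which returns $f(S)$ for a given set $S$, and to an \emph{independence oracle}, which tells whether $S$ is independent. Let $n$ be the size of the ground set and $k$ the rank of the constraint. Badanidiyuru and Vondr\'{a}k~\cite{BV14} began the systematic study of this question. Buchbinder, Feldman and Schwartz~\cite{BFS17} showed that, for a matroid constraint, queries of one type can be traded for queries of the other. They asked whether this tradeoff is inherent. Terao~\cite{T26} recently showed that $n \cdot \mathrm{poly}(\log n, 1/\ee)$ queries of both types suffice. For a cardinality constraint, random sampling reduces the cost to $O(n \log(1/\ee))$ value oracle queries~\cite{BFS17,MBKVK15}.

All these fast algorithms guarantee $1-1/e-\ee$, and all become slower as $\ee$ decreases. Much less is known about the ratio $1-1/e$ itself. For a cardinality constraint, it can be reached with $O(n\log k)$ queries by running the sampling algorithm with $\ee = \Theta(1/k)$. For a matroid constraint, Filmus and Ward~\cite{FW14} reach it by guessing an element of the optimal solution, which leads to $\tilde{O}(n^2k^7)$ queries. The lower bounds leave a gap as well. For general $k$, the best one is smaller than $n$ by a polylogarithmic factor~\cite{PR25}. Thus, even for a cardinality constraint, it was not known whether the optimal ratio costs more or less than a linear number of queries.

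\subsection{Our Results}

Our main result answers this question. It consists of an algorithm and a matching lower bound. Throughout the paper, $OPT$ denotes an optimal solution.

\begin{theorem} \label{th:cardinality}
There exists a randomized algorithm that, given a non-negative monotone submodular function $f : 2^\NN \to \RR^+$ and an integer $1 \le k \le n$, finds a set $S$ of size at most $k$ such that:
\begin{enumerate}
\item $\E[f(S)] \ge \left(1-(1-1/k)^k\right) \cdot f(OPT)$.
\item The algorithm always performs at most $7n$ value oracle queries.
\end{enumerate}
\end{theorem}

\begin{theorem} \label{th:lower}
Let $\rho \in (0,1]$ and $1 \le k \le \rho n/4$. Consider a randomized algorithm that, for every non-negative additive function $f$, finds a set $S$ of size at most $k$ with $\E[f(S)] \ge \rho \cdot f(OPT)$. This algorithm must perform more than $(\rho/20)^8 \cdot n$ value oracle queries in the worst case.
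\end{theorem}

Hence, for every constant $\rho \le 1-1/e$ and every $k \le \rho n/4$, the query complexity of a $\rho$-approximation is $\Theta(n)$. Up to a constant factor, the optimal ratio costs no more than a ratio of $1/100$. Some restriction on $k$ is necessary in Theorem~\ref{th:lower}, since a uniformly random set of size $k$ is a $(k/n)$-approximation.

The algorithm of Theorem~\ref{th:cardinality} is the sampling algorithm of~\cite{BFS17,MBKVK15} with sample sizes that grow over time. Its samples have average size $O(n/k)$, so a typical iteration misses all the elements of $OPT$ with a constant probability. The usual analysis charges such a miss to $\ee$. We show that an iteration which is likely to miss all the good elements is also likely to \emph{pick} an element of $OPT$. This speeds up the later iterations by enough to pay for the misses.

\paragraph{Additional Results.}
We also remove the $\ee$ for a general matroid constraint, at a cost that is nearly linear in $n$.

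\begin{theorem} \label{th:matroid}
There exists a randomized algorithm that, given a non-negative monotone submodular function $f : 2^\NN \to \RR^+$, a matroid $\MM = (\NN,\II)$ of rank $k$ and a parameter $\delta \in (0,1/2)$, finds a set $S \in \II$ such that:
\begin{enumerate}
\item With probability at least $1-\delta$, $f(S) \ge \left(1 - \frac{1}{e} + \frac{1}{2000k^6}\right) \cdot f(OPT)$.
\item The algorithm performs $n \cdot k^{O(1)} \log(n/\delta)$ value oracle queries.
\item The algorithm performs $n \cdot k^{O(1)}$ independence oracle queries.
\end{enumerate}
\end{theorem}

For $\delta = 1/(2000k^6)$, the ratio exceeds $1-1/e$ also in expectation. By Theorem~\ref{th:lower}, the dependence on $n$ is optimal up to the logarithm. The dependence on $k$ is a polynomial of high degree, which we have not tried to optimize. The theorem therefore gives $n^{1+o(1)}$ queries when $k = n^{o(1)}$, but it does not settle the problem for large ranks.

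\subsection{Additional Related Work}

For a cardinality constraint, Kuhnle~\cite{K21} and Li et al.~\cite{LFKK22} gave deterministic $(1-1/e-\ee)$-approximation algorithms that use $O_\ee(n)$ queries. They also proved lower bounds of $\Omega(n/k)$ queries, and Li et al.\ proved a bound of $\Omega(n/\log n)$ for $k = \Theta(n)$. Peng and Rubinstein~\cite{PR25} obtained $\tilde{\Omega}(n)$ for general $k$, including for additive functions. Growing sample sizes were used before by Hashemi et al.~\cite{HVV22}, with the different aim of recovering an optimal support.

For a matroid constraint, the bounds of~\cite{BFS17} were improved by Kobayashi and Terao~\cite{KT24} and by Buchbinder and Feldman~\cite{BF24,BF25}, before the nearly-linear algorithm of~\cite{T26}. Ganz Rozenman et al.~\cite{GKSS26} used a Poisson process to get $n \cdot \mathrm{poly}(1/\ee)$ queries for partition matroids. All these bounds are for the ratio $1-1/e-\ee$. Our matroid algorithm uses the potential function of Filmus and Ward~\cite{FW14}.

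The proof of Theorem~\ref{th:lower} borrows from lower bounds for adaptive sparse recovery~\cite{ACD13,PW13}. Those works hide a sparse signal in Gaussian noise, and exploit the fact that adaptive linear measurements may be assumed to be orthonormal. We need bounded noise, and therefore cannot use the rotation invariance of the Gaussian distribution.

\paragraph{Paper Organization.}
Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:cardinality} and~\ref{sec:lower} prove Theorems~\ref{th:cardinality} and~\ref{th:lower}, respectively. Section~\ref{sec:matroid} proves Theorem~\ref{th:matroid}. These three sections can be read independently.

\section{Preliminaries} \label{sec:prelim}

We write $S+u$ for $S \cup \{u\}$, $S-u$ for $S \setminus \{u\}$, and $f(u \mid S)$ for $f(S+u)-f(S)$. Singletons are written without braces when they are arguments of a set function. Oracle answers are exact real numbers. Let $V = f(OPT)$. By monotonicity, we may assume $|OPT| = k$. Monotonicity and submodularity imply that
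\begin{equation} \label{eq:basic}
	f(S) + \sum_{u \in T} f(u \mid S) \ge f(S \cup T) \ge f(T) \qquad \forall S,T \subseteq \NN .
\end{equation}

The greedy algorithm uses at most $nk$ queries of each type. Its ratio is $1-(1-1/k)^k$ for a cardinality constraint~\cite{NWF78}, and $1/2$ for a matroid constraint~\cite{FNW78}. We also need the following exchange property.

\begin{lemma}[\cite{B69}; see Corollary~39.12a of~\cite{S03}] \label{le:exchange}
For every two bases $A$ and $B$ of a matroid there is a bijection $\pi : A \to B$, equal to the identity on $A \cap B$, such that $A-u+\pi(u)$ is a base for every $u \in A$.
\end{lemma}

\section{Cardinality Constraint via Random Sampling} \label{sec:cardinality}

In this section we prove Theorem~\ref{th:cardinality}. For $k \le 7$ the greedy algorithm already has the required properties, so we assume $k \ge 8$ and use Algorithm~\ref{alg:sampling}. Its index $j$ counts the iterations that remain after the current one. Ties are broken according to a fixed order of $\NN$.

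\begin{algorithm}[ht]
\caption{\textsf{Growing Sample Greedy}$(f,k)$} \label{alg:sampling}
\DontPrintSemicolon
Let $S \gets \varnothing$.\;
\For{$j = k-1$ \textbf{down to} $0$}
{
	Let $m_j \gets \min\left\{n, \left\lceil \frac{n}{k}\left(2+\ln\frac{6k}{j}\right)\right\rceil\right\}$ if $j \ge 1$, and $m_j \gets n$ if $j = 0$.\;
	Let $M$ be a uniformly random subset of $\NN$ of size $m_j$.\;
	Let $u$ be the element of $M$ maximizing $f(S+u)$, and update $S \gets S+u$.\;
}
\Return{$S$}.
\end{algorithm}

\begin{observation}
Algorithm~\ref{alg:sampling} performs at most $7n$ value oracle queries.
\end{observation}
\begin{proof}
Iteration $j$ performs $m_j$ queries. Since $\sum_{j=1}^{k-1}\ln(k/j) = \ln(k^k/k!) \le k$,
\[
	\sum_{j=0}^{k-1} m_j \le n + k + \frac{n}{k}\bigl(k(2+\ln 6)+k\bigr) \le (5+\ln 6)\,n < 7n . \qedhere
\]
\end{proof}

To analyze the ratio, let $\beta_j = j/(2k^2)$, and define the potential
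\[
	\Psi_j = \bigl(V-f(S)\bigr)\cdot\bigl(1-\beta_j\,|S \cap OPT|\bigr) ,
\]
where $S$ is the solution at the time when $j$ iterations remain. The second factor credits the algorithm for every optimal element it holds. This credit shrinks to zero as the remaining time runs out. In particular, $\Psi_k \le V$, and $\Psi_0$ is the final value of $V-f(S)$.

Fix an iteration $j$, and condition on all the earlier random choices. Let $S$ be the solution at the beginning of the iteration, and let $D = V-f(S)$ and $r = |OPT \setminus S| \ge 1$. Order $\NN$ by non-increasing marginal contribution to $S$, breaking ties as the algorithm does. The chosen element $u$ is then the first element of $M$ in this order. Let $o_1,\dots,o_r$ be the elements of $OPT \setminus S$ in the same order. For $1 \le \ell \le r$, define
\[
	Q_\ell = \Pr[u \text{ appears strictly after } o_\ell] \qquad\text{and}\qquad H_\ell = \Pr[u \in \{o_1,\dots,o_\ell\}] .
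\]
The next lemma bounds the probability of a miss in terms of the probability of picking an optimal element.

\begin{lemma} \label{le:miss}
For every $1 \le \ell \le r$, $\;Q_\ell \le (1-\ell/k)^2 + \beta_j(\ell-1)H_\ell$.
\end{lemma}
\begin{proof}
If $m_j = n$, then $Q_\ell = 0$. So assume $p = m_j/n < 1$, which implies $j \ge 1$. Let $x = \ell/k$, $\theta = \sqrt{j/(6k)}$ and $c = 2+2\ln(1/\theta)$. Note that $p \ge c/k$.

Let $P_i$ be the probability that $M$ contains no element preceding $o_i$. Conditioned on this event, $o_i$ belongs to $M$ with probability at least $p$. Hence, $Q_i \le (1-p)P_i$, and clearly $P_{i+1} \le Q_i$. It follows that $Q_\ell \le (1-p)^\ell$, and that for every $i \le \ell$,
\[
	\Pr[u = o_i] = P_i - Q_i \ge \frac{p}{1-p}\cdot Q_i \ge p\,(1-p)^{-(\ell-i+1)} \cdot Q_\ell .
\]
Summing over $i$ gives $H_\ell \ge ((1-p)^{-\ell}-1)\,Q_\ell$. Since $(1-p)^\ell \le e^{-cx}$, we get
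\begin{equation} \label{eq:two}
	Q_\ell \le e^{-cx} \qquad\text{and}\qquad H_\ell \ge (e^{cx}-1)\,Q_\ell .
\end{equation}

The function $-\ln(1-t)/t$ increases on $(0,1)$. At $t = 1-\theta$ its value is at most $1+\ln(1/\theta) = c/2$, because $\theta\ln(1/\theta) \le 1-\theta$. Therefore, $e^{-ct} \le (1-t)^2$ for all $0 \le t \le 1-\theta$. If $x \le 1-\theta$, the lemma now follows from the first part of~\eqref{eq:two}.

Suppose that $x > 1-\theta$. Then $e^{cx} \ge \theta^{-2} = 6k/j$, and so $e^{cx}-1 \ge 5k/j$. Moreover, $\theta < 0.41$ and $k \ge 8$ imply $\ell-1 \ge 0.59k-1 \ge 0.4k$. By the second part of~\eqref{eq:two},
\[
	\beta_j(\ell-1)H_\ell \ge \frac{j}{2k^2}\cdot 0.4k \cdot \frac{5k}{j}\cdot Q_\ell = Q_\ell . \qedhere
\]
\end{proof}

Let $g = f(u \m\S)$ be the gain of the iteration, and let $I$ be the indicator of the event $u \in OPT \setminus S$. Since $S+u$ is feasible, $0 \le g \le D$. We measure the progress of the iteration by
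\[
	Z = g + \beta_j I\,(D-g) .
\]

\begin{lemma} \label{le:progress}
$\E[Z] \ge \frac{D}{k}\left(2-\frac{r}{k}\right)$.
\end{lemma}
\begin{proof}
We may assume $D > 0$. By~\eqref{eq:basic}, $\sum_{\ell} f(o_\ell \mid S) \ge D$. Scaling these marginals down, we get numbers $a_1 \ge \dots \ge a_r \ge a_{r+1} = 0$ with $a_\ell \le f(o_\ell \mid S)$ and $\sum_\ell a_\ell = D$. The coefficients $\alpha_\ell = \ell(a_\ell-a_{\ell+1})/D$ are non-negative and sum to $1$.

Let $Y_\ell$ indicate that $u$ appears no later than $o_\ell$, and let $g' = D\sum_\ell \alpha_\ell Y_\ell/\ell$. If $i$ is the first index with $Y_i = 1$, then $g' = a_i \le g$. If there is no such index, then $g' = 0 \le g$. As $Z$ is a non-decreasing function of $g$,
\[
	Z \ge g' + \beta_j I\,(D-g') = D\sum_{\ell=1}^r \alpha_\ell\left[\frac{Y_\ell}{\ell} + \beta_j I\left(1-\frac{Y_\ell}{\ell}\right)\right]
	\ge D\sum_{\ell=1}^r \frac{\alpha_\ell}{\ell}\bigl[Y_\ell + \beta_j(\ell-1)I\bigr] .
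\]
We have $\E[Y_\ell] = 1-Q_\ell$ and $\E[I] \ge H_\ell$. Thus, Lemma~\ref{le:miss} gives
\[
	\E[Z] \ge D\sum_{\ell=1}^r \frac{\alpha_\ell}{\ell}\left[1-\left(1-\frac{\ell}{k}\right)^2\right]
	= \frac{D}{k}\sum_{\ell=1}^r \alpha_\ell\left(2-\frac{\ell}{k}\right) \ge \frac{D}{k}\left(2-\frac{r}{k}\right) . \qedhere
\]
\end{proof}

\begin{corollary} \label{co:potential}
$\E[\Psi_j] \le (1-1/k)\cdot\Psi_{j+1}$.
\end{corollary}
\begin{proof}
Let $y = k-r = |S \cap OPT|$ and $\psi = 1-\beta_j y \in [1/2,1]$. Then
\[
	\Psi_j = (D-g)(\psi-\beta_j I) \le \psi\,(D-g)(1-\beta_j I) = \psi\,(D-Z) .
\]
By Lemma~\ref{le:progress} and the bound $\psi \ge 1/2$,
\[
	\E[\Psi_j] \le \psi D\left(1-\frac1k-\frac{y}{k^2}\right)
	\le \left(1-\frac1k\right) D\left(\psi-\frac{y}{2k^2}\right) = \left(1-\frac1k\right)\Psi_{j+1} . \qedhere
\]
\end{proof}

We now remove the conditioning and apply Corollary~\ref{co:potential} to all $k$ iterations. This gives $\E[\Psi_0] \le (1-1/k)^k \cdot V$, which completes the proof of Theorem~\ref{th:cardinality}.

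\section{A Linear Lower Bound} \label{sec:lower}

In this section we prove Theorem~\ref{th:lower}. Identify $\NN$ with $\{1,\dots,n\}$, and let $\mu = 4/\rho$. Let $H$ be a uniformly random set of $k$ \emph{heavy} elements. Independently of $H$, let $z_1,\dots,z_n$ be independent random variables with density $\frac{315}{256}(1-t^2)^4$ on $(-1,1)$. The hard instance is
\[
	f(S) = \sum_{v \in S}(1+z_v) + \mu\,|S \cap H| .
\]
This function is additive and non-negative, and $f(OPT) \ge \mu k$. A set $S$ of size at most $k$ has value at most $2k+\mu|S \cap H|$. Thus, the output of a $\rho$-approximation algorithm must satisfy
\begin{equation} \label{eq:must}
	\E\bigl[|S \cap H|\bigr] \ge (\rho-2/\mu)\,k = \rho k/2 .
\end{equation}
By fixing the random bits, we may assume that~\eqref{eq:must} is achieved by a deterministic algorithm that performs at most $q$ queries.

The idea is as follows. Making an element $u$ heavy changes the weight vector by $\mu e_u$, where $e_u$ is the unit vector of $u$. The algorithm sees only the projection of this change on the span of its queries. For most $u$ this projection is short, and so it can be absorbed by the noise $z$.

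Fix a set $H'$ of $k-1$ elements. For every $z \in \RR^n$, let $S(z)$ be the output of the algorithm when a query $T$ is answered by $\sum_{v \in T}(1+z_v)+\mu|T \cap H'|$. On answer sequences that no legal instance produces, we let the algorithm stop and return $\varnothing$. The output on the instance with heavy set $H'+u$ is then $S(z+\mu e_u)$.

Apply the Gram--Schmidt process to the incidence vectors of the queries, and let $a_1(z),\dots,a_q(z)$ be the result. We set $a_t(z) = 0$ if query $t$ is not made, or if it is spanned by the earlier queries. Let $P(z) = \sum_t a_t(z)a_t(z)^T$ be the orthogonal projection on the span of the queries. Both $a_t(z)$ and $P(z)$ take finitely many values. Induction on $t$ gives the following.

\begin{observation} \label{ob:invariance}
If $d$ is orthogonal to $a_1(z),\dots,a_t(z)$, then the runs on $z$ and $z+d$ receive the same first $t$ answers. In particular, they agree on $a_{t+1}$, and if $P(z)d = 0$, then they are identical.
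\end{observation}

Let $p(z)$ be the joint density of $z$. It is twice continuously differentiable on $\RR^n$, and vanishes outside the open cube $(-1,1)^n$. Inside the cube, $p(z)$ is proportional to $\exp(-\sum_v \phi(z_v))$, where $\phi(t) = -4\ln(1-t^2)$. Define
\[
	\xi_v = \phi'(z_v) , \qquad \delta_v = 1-|z_v| , \qquad Y = \sum_v P_{vv}(z)\,\delta_v^{-2} .
\]
Direct calculations give $\phi''(t) \le 8/(1-|t|)^2$ and $\E[\delta_v^{-4}] = \frac{315}{256}\cdot\frac{62}{5} < 16$.

\begin{lemma} \label{le:moments}
$\E[Y] \le 4\sqrt{qn}$ and $\E\bigl[\|P(z)\xi\|_2^2\bigr] \le 32\sqrt{qn}$.
\end{lemma}
\begin{proof}
The diagonal entries of $P(z)$ lie in $[0,1]$ and sum to at most $q$. By the Cauchy--Schwarz inequality, $Y^2 \le q\sum_v \delta_v^{-4}$, which implies the first bound.

For the second bound, fix $t$ and a non-zero value $a$ of $a_t(z)$. By Observation~\ref{ob:invariance}, the set $\{z : a_t(z) = a\}$ is a union of lines in direction $a$. The second derivative of $p$ in direction $a$ integrates to zero along each such line. Inside the cube, this derivative equals $p(z)\left(\langle a,\xi\rangle^2 - \sum_v a_v^2\,\phi''(z_v)\right)$. Integrating over the set, and then summing over $a$ and $t$, we get
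\[
	\E\bigl[\|P(z)\xi\|_2^2\bigr] = \sum_t \E\bigl[\langle a_t(z),\xi\rangle^2\bigr] = \E\Bigl[\sum_v P_{vv}(z)\,\phi''(z_v)\Bigr] \le 8\,\E[Y] . \qedhere
\]
\end{proof}

\begin{lemma} \label{le:shift}
$\sum_{u} \Pr[u \in S(z+\mu e_u)] \le k + 6\mu n\,(q/n)^{1/4} + 64\mu^2 n\,(q/n)^{1/2}$.
\end{lemma}
\begin{proof}
Fix $u$, and let $B = \{z : u \notin S(z)\}$ and $d(z) = \mu P(z)e_u$. Partition $B$ according to the value $P$ of $P(z)$. By Observation~\ref{ob:invariance}, each part is invariant under translation by $\mu(e_u-Pe_u)$. Changing variables separately in each part gives
\[
	\Pr[z+\mu e_u \in B] = \int_B p(z-\mu e_u)\,dz = \int_B p(z-d(z))\,dz .
\]
Consequently,
\begin{equation} \label{eq:transport}
	\Pr[u \in S(z+\mu e_u)] \le \Pr[u \in S(z)] + \E\left[\max\left\{0,\,1-\frac{p(z-d(z))}{p(z)}\right\}\right] .
\end{equation}

Let $X_u = \sum_v d_v(z)^2/\delta_v^2$. We claim that the maximum in~\eqref{eq:transport} is at most $|\langle\xi,d(z)\rangle|+16X_u$. This is clear if $X_u > 1/4$. Otherwise, $|d_v(z)| \le \delta_v/2$ for every $v$, and so $\phi'' \le 32/\delta_v^2$ between $z_v$ and $z_v-d_v(z)$. Taylor's theorem then gives
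\[
	\ln\frac{p(z)}{p(z-d(z))} \le |\langle\xi,d(z)\rangle|+16X_u ,
\]
and the claim follows because $1-e^{-y} \le y$.

It remains to sum over $u$. We have $\sum_u \Pr[u \in S(z)] \le k$. Since $P(z)$ is an orthogonal projection, $\sum_u X_u = \mu^2 Y$. Finally, $\sum_u |\langle\xi,\mu P(z)e_u\rangle| \le \mu\sqrt{n}\,\|P(z)\xi\|_2$. The lemma now follows from Lemma~\ref{le:moments} and Jensen's inequality.
\end{proof}

Assume that $q \le (\rho/20)^8 n$. Then the bound of Lemma~\ref{le:shift} is at most $k+0.07\rho n$. The set $H$ can be generated by choosing a uniformly random $H'$ and then a uniformly random $u \notin H'$. Given $H$, the element $u$ is uniform in $H$. Thus, for $k \le \rho n/4$,
\[
	\frac{\E[|S \cap H|]}{k} = \Pr[u \in S] \le \frac{k+0.07\rho n}{n-k+1} \le \frac{0.32\rho}{0.75} < \frac{\rho}{2} .
\]
This contradicts~\eqref{eq:must}, and completes the proof of Theorem~\ref{th:lower}.

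\section{General Matroid Constraint} \label{sec:matroid}

In this section we prove Theorem~\ref{th:matroid}. We remove the self-loops of $\MM$, and subtract $f(\varnothing)$ from $f$. A ratio obtained for the new function holds for the original one as well. We then run the greedy algorithm. If its value is $0$, every solution is optimal. Otherwise, we divide $f$ by twice this value. Hence, from now on,
\[
	f(\varnothing) = 0 , \qquad 1/2 \le V \le 1 , \qquad f(v) \le 1 \quad \forall v \in \NN .
\]

\subsection{Problem Specific Preliminaries}

\paragraph{The potential.}
Let $\RSet_p(X)$ contain every element of $X$ independently with probability $p$. Define
\[
	\Phi(X) = \int_0^1 \frac{e^p}{p}\,\E[f(\RSet_p(X))]\,dp
	\qquad\text{and}\qquad
	\gamma_X(v) = \int_0^1 e^p\,\E[f(v \mid \RSet_p(X))]\,dp .
\]
Up to scaling, $\Phi$ is the potential of Filmus and Ward~\cite{FW14}. For $v \notin X$ we have $\Phi(X+v)-\Phi(X) = \gamma_X(v)$. By submodularity, $\gamma_X(v)$ does not increase when $X$ grows. Also, $0 \le \gamma_X(v) \le 2$, and thus $0 \le \Phi(A) \le 2k$ for every base $A$. For $u \in A$, let $\lambda_A(u) = \gamma_{A-u}(u)$ be the loss from removing $u$.

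The \emph{slack} of a set $R$ is
\[
	\sigma(R) = f(R) + \sum_{o \in OPT} f(o \mid R) - V .
\]
It is non-negative by~\eqref{eq:basic}. Let $\Sigma(A) = \int_0^1 e^p\,\E[\sigma(\RSet_p(A))]\,dp$. The next lemma is the calculation behind the analysis of~\cite{FW14}, written as an equality.

\begin{lemma} \label{le:identity}
For every base $A$,
\[
	e\cdot f(A)-(e-1)V = \Sigma(A) + \sum_{u \in A}\lambda_A(u) - \sum_{o \in OPT}\gamma_A(o) .
\]
\end{lemma}
\begin{proof}
Let $F(p) = \E[f(\RSet_p(A))]$. Then $F'(p) = \sum_{u \in A}\E[f(u \mid \RSet_p(A-u))]$. Integration by parts gives $\sum_u \lambda_A(u) = e\cdot f(A) - \int_0^1 e^pF(p)\,dp$. By the definition of $\sigma$, we have $\sum_o \gamma_A(o) = (e-1)V - \int_0^1 e^pF(p)\,dp + \Sigma(A)$. Subtracting the two equalities proves the lemma.
\end{proof}

\paragraph{Chains and layers.}
Our algorithm maintains a chain of flats $\varnothing = Y_0 \subsetneq Y_1 \subsetneq \dots \subsetneq Y_h = \NN$ of $\MM$. The sets $Y_i \setminus Y_{i-1}$ are its \emph{layers}. A base $A$ is \emph{consistent} if $|A \cap Y_i| = \rank(Y_i)$ for every $i$. The consistent bases are exactly the bases of the matroid $\bigoplus_i (\MM|Y_i)/Y_{i-1}$, so Lemma~\ref{le:exchange} applies to them.

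A \emph{swap} of a consistent base $A$ is a pair $(u,v)$, with $u \in A$ and $v \notin A-u$, such that $A-u+v$ is a consistent base. Equivalently, $A-u+v$ is a base of $\MM$, and $u$ and $v$ belong to the same layer. We allow $v = u$. The \emph{gain} of the swap is
\[
	\Gamma_A(u,v) = \Phi(A-u+v)-\Phi(A) = \gamma_{A-u}(v)-\lambda_A(u) .
\]

Let $A^+$ be a non-empty proper subset of $A \cap (Y_i \setminus Y_{i-1})$. To \emph{refine the chain by $(A,A^+)$} is to insert the flat $Y = \spn((A \cap Y_{i-1}) \cup A^+)$ into it. This takes at most $n$ independence oracle queries. The flat $Y$ lies strictly between $Y_{i-1}$ and $Y_i$, and $A$ remains consistent. Since ranks increase along the chain, it can be refined at most $k-1$ times.

\subsection{Intuition and Techniques}

Lemma~\ref{le:identity} shows that a local maximum of $\Phi$ is a $(1-1/e)$-approximation. However, $\Phi$ can only be estimated, and so the search ends at an approximate local maximum. To pay for this error we need a surplus of $1/\mathrm{poly}(k)$. Guessing an element of $OPT$ yields such a surplus, but multiplies the number of queries by $n$.

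We show that $O(k^2)$ candidates can replace these $n$ guesses. Suppose that a local maximum $A$ has no surplus. Then replacing an element $u \in A$ by its partner $o \in OPT$ hardly changes $\Phi$. Hence, $o$ belongs to the set $X_u$ of replacements for $u$ that are almost as good as $u$. We choose $2k$ elements of $X_u$ greedily with respect to $f$, ignoring the matroid. The element $o$ need not be among them. Nevertheless, the following lemma shows that some chosen element overlaps with $o$, or else there is slack. Either alternative creates a surplus in Lemma~\ref{le:identity}.

Let $\textsf{Greedy}(X)$ be the set obtained from $\varnothing$ by adding, $2k$ times, an element of $X$ with the largest marginal contribution. The same element may be chosen more than once.

\begin{lemma} \label{le:greedy}
Let $o \in OPT$ satisfy $f(o) \ge V/k$. If $o \in X$ and $G = \textsf{Greedy}(X)$, then
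\[
	\sigma(\varnothing) + \sum_{v \in G}\bigl[\sigma(v) + f(o) - f(o \mid v)\bigr] \ge \frac{V}{2k} .
\]
\end{lemma}
\begin{proof}
Denote the left-hand side by $E$, and assume $E < V/(2k)$. Let $T = OPT-o$. For every $v \in G$, Inequality~\eqref{eq:basic} gives
\[
	f(T+v) \le f(v)+\sum_{o' \in T}f(o' \mid v) = V+\sigma(v)-f(o \mid v) .
\]
Since $f(T) \ge V-f(o)$, we get $f(v \mid T) \le \sigma(v)+f(o)-f(o \mid v)$. In addition, $f(T) \le \sum_{o' \in T}f(o') = V+\sigma(\varnothing)-f(o)$. Therefore,
\[
	f(T \cup G) \le f(T)+\sum_{v \in G}f(v \mid T) \le V-f(o)+E < V-\frac{V}{2k} .
\]
In particular, $f(G) \le V$. As $o \in X$, each of the $2k$ greedy steps gains at least $f(o \mid G)$, and so $f(o \mid G) \le V/(2k)$. Thus, $V \le f(T \cup G)+f(o \mid G) < V$, which is a contradiction.
\end{proof}

One difficulty remains. An overlap between $v$ and $o$ helps only if $v$ can serve as the partner of $o$ in the base $A-u+v$. This is automatic in a partition matroid with unit capacities, but not in a general matroid. We show that the only obstacle is a large gap between the losses of two elements in the same layer. Such a gap reveals a flat that $OPT$ spans, and the algorithm adds this flat to its chain.

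\subsection{Main Algorithm}

Let $s = 1/(2000k^7)$. To \emph{examine} a consistent base $A$ is to query $f(A)$, to list all the swaps of $A$, and to compute an estimate of $\gamma_{A-u}(v)$ for every swap $(u,v)$. These estimates define estimates $\hat\lambda_A$ and $\hat\Gamma_A$ of the losses and gains.

To estimate $\gamma_X(v)$, we draw $p$ with density $e^p/(e-1)$ and evaluate $(e-1)f(v \mid \RSet_p(X))$. This is an unbiased estimator with values in $[0,2]$. We average $O(s^{-2}\log(n/\delta))$ fresh samples. By Hoeffding's inequality, the error is at most $s$ except with probability $\delta/\mathrm{poly}(n)$, for a polynomial of our choice.

\begin{algorithm}[ht]
\caption{\textsf{Local Search with Greedy Probes}$(f,\MM)$} \label{alg:matroid}
\DontPrintSemicolon
Let the chain be $\varnothing \subsetneq \NN$, and let $A$ be an arbitrary base.\;
Begin a new round by examining $A$. \label{ln:round}\;
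\If{$A$ has a swap $(u,v)$ with $\hat\Gamma_A(u,v) > 3s$ \label{ln:first}}
{
	Set $A \gets A-u+v$, and go to Line~\ref{ln:round}.\;
}
\ForEach{$u \in A$}
{
	Let $X_u \gets \{v : (u,v) \text{ is a swap of } A \text{ and } \hat\Gamma_A(u,v) \ge -10ks\}$.\;
	\ForEach{$v \in \textsf{Greedy}(X_u)$}
	{
		Let $A' \gets A-u+v$, and examine $A'$.\;
		\If{$A'$ has a swap $(u',v')$ with $\hat\Gamma_{A'}(u',v') > 15ks$ \label{ln:second}}
		{
			Set $A \gets A'-u'+v'$, and go to Line~\ref{ln:round}.\;
		}
		\If{the elements of $A'$ in some layer can be split into non-empty sets $A^+$ and $A^-$ with $\min_{A^+}\hat\lambda_{A'} - \max_{A^-}\hat\lambda_{A'} > 40k^2s$ \label{ln:gap}}
		{
			Refine the chain by $(A',A^+)$, set $A \gets A'$, and go to Line~\ref{ln:round}.\;
		}
	}
}
\Return{the examined base with the largest value of $f$}.
\end{algorithm}

Our algorithm is Algorithm~\ref{alg:matroid}. We begin by bounding its number of rounds.

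\begin{observation} \label{ob:rounds}
If all the estimates have error at most $s$, then Algorithm~\ref{alg:matroid} terminates within $O(k^8)$ rounds.
\end{observation}
\begin{proof}
Each estimated gain has error at most $2s$. A round ended by the test on Line~\ref{ln:first} increases $\Phi(A)$ by more than $s$. A round ended by the test on Line~\ref{ln:second} increases it by more than $15ks-10ks-4s \ge s$. Fewer than $k$ rounds are ended by the test on Line~\ref{ln:gap}, and each of them decreases $\Phi(A)$ by at most $12ks$. Since $0 \le \Phi(A) \le 2k$, there are $O(k/s) = O(k^8)$ rounds.
\end{proof}

We stop the algorithm if it exceeds this number of rounds. A round examines $O(k^2)$ bases. Each examination uses at most $nk$ independence oracle queries and at most $nk$ estimates. The other steps are cheaper. Hence, the algorithm performs $O(nk^{11})$ independence oracle queries and $O(nk^{25}\log(n/\delta))$ value oracle queries. By a union bound, with probability at least $1-\delta$ all the estimates have error at most $s$. We condition on this event from now on.

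\subsection{Analysis of the Approximation Ratio}

Assume towards a contradiction that
\begin{equation} \label{eq:bad}
	f(A) \le (1-1/e)V+ks \qquad\text{for every examined base } A .
\end{equation}
Under this assumption, every inequality in the analysis of a local maximum must be almost tight.

\begin{lemma} \label{le:tight}
Suppose that $OPT$ is consistent. Let $A$ be an examined consistent base, all of whose swaps have gain at most $b$, where $b \ge 0$. Let $\pi : A \to OPT$ be the bijection given by Lemma~\ref{le:exchange} for consistent bases, and let $\eta = 3ks+kb$. Then
\[
	\Sigma(A) \le \eta \qquad\text{and}\qquad \gamma_A(\pi(u)) \ge \lambda_A(u)-\eta \quad \forall u \in A .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{le:identity} and~\eqref{eq:bad},
\[
	\Sigma(A)+\sum_{u \in A}\bigl[\lambda_A(u)-\gamma_A(\pi(u))\bigr] \le e\cdot ks \le 3ks .
\]
The term $\Sigma(A)$ is non-negative. Each bracket is at least $-b$, because $(u,\pi(u))$ is a swap and $\gamma_A(\pi(u)) \le \gamma_{A-u}(\pi(u))$. Both claims follow.
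\end{proof}

We apply Lemma~\ref{le:tight} in two situations.
\begin{itemize}
\item If the test on Line~\ref{ln:first} fails for $A$, we may take $b = 5s$, and then $\eta = 8ks$.
\item If the test on Line~\ref{ln:second} fails for $A'$, we may take $b = 17ks$, and then $\eta \le 20k^2s$.
\end{itemize}

\begin{lemma} \label{le:consistent}
$OPT$ is consistent throughout the execution of Algorithm~\ref{alg:matroid}.
\end{lemma}
\begin{proof}
Initially, every base is consistent. Consider a refinement by $(A',A^+)$ that inserts the flat $Y$ between $Y_{i-1}$ and $Y_i$, and assume that $OPT$ was consistent before it. Let $\pi : A' \to OPT$ be as in Lemma~\ref{le:tight}. We claim that $\pi(A^+) \subseteq Y$.

Suppose that $o = \pi(w) \notin Y$ for some $w \in A^+$. Then $o \ne w$, and so $o \notin A'$. The element $o$ belongs to the layer $Y_i \setminus Y_{i-1}$. Hence, the unique circuit of $A'+o$ is contained in $(A' \cap Y_i)+o$. Since $o \notin Y$, this circuit contains an element $w' \in A^-$, and thus $(w',o)$ is a swap of $A'$. By Lemma~\ref{le:tight} and the test on Line~\ref{ln:gap},
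\[
	\Gamma_{A'}(w',o) \ge \gamma_{A'}(o)-\lambda_{A'}(w')
	\ge \lambda_{A'}(w)-\lambda_{A'}(w')-20k^2s
	> 20k^2s-2s > 17ks .
\]
This is impossible, since the test on Line~\ref{ln:second} failed for $A'$.

The set $\pi(A^+)$ is disjoint from $Y_{i-1}$. Therefore, $|OPT \cap Y| \ge \rank(Y_{i-1})+|A^+| = \rank(Y)$, and $OPT$ remains consistent.
\end{proof}

Consider now the last round, in which all the tests fail, and let $A$ be the base with which it begins. Since $V \le \sum_{o \in OPT}f(o)$, some element $o \in OPT$ has $f(o) \ge V/k$. Let $u \in A$ be the element that Lemma~\ref{le:tight} maps to $o$. Then
\[
	\Gamma_A(u,o) \ge \gamma_A(o)-\lambda_A(u) \ge -8ks .
\]
Hence, $\hat\Gamma_A(u,o) \ge -10ks$, which means that $o \in X_u$. Let $G = \textsf{Greedy}(X_u)$.

\begin{lemma} \label{le:small}
We have $\sigma(\varnothing) \le 16k^2s$. Moreover, every $v \in G$ satisfies $\sigma(v) \le 40k^4s$ and $f(o)-f(o \mid v) \le 80k^5s$.
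\end{lemma}
\begin{proof}
Since $\sigma$ is non-negative, Lemma~\ref{le:tight} gives
\[
	8ks \ge \Sigma(A) \ge \sigma(\varnothing)\int_0^1(1-p)^k\,dp = \frac{\sigma(\varnothing)}{k+1} ,
\]
which proves the first claim. Fix $v \in G$, and let $A' = A-u+v$. In the same way,
\[
	20k^2s \ge \Sigma(A') \ge \sigma(v)\int_0^1 p(1-p)^{k-1}\,dp = \frac{\sigma(v)}{k(k+1)} ,
\]
which proves the second claim.

For the third claim, let $w \in A'$ be the element that Lemma~\ref{le:tight}, applied to $A'$, maps to $o$. The elements $w$, $o$, $u$ and $v$ all lie in one layer. The test on Line~\ref{ln:gap} failed, so consecutive estimated losses in this layer differ by at most $40k^2s$. Therefore,
\[
	\gamma_{A'}(o) \ge \lambda_{A'}(w)-20k^2s \ge \lambda_{A'}(v)-40k^2(k-1)s-2s-20k^2s .
\]
On the other hand, $(v,o)$ is a swap of $A'$, because $A'-v = A-u$. Hence, $\gamma_{A-u}(o) \le \lambda_{A'}(v)+17ks$. Combining the two bounds, we get
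\[
	\gamma_{A-u}(o)-\gamma_{A'}(o) \le 40k^3s .
\]
The left-hand side equals $\int_0^1 e^p\,p\cdot\E[f(o \mid R)-f(o \mid R+v)]\,dp$, where $R = \RSet_p(A-u)$. By submodularity, the expression inside the expectation is never negative. Keeping only the outcome $R = \varnothing$ gives
\[
	40k^3s \ge \bigl[f(o)-f(o \mid v)\bigr]\int_0^1 p(1-p)^{k-1}\,dp = \frac{f(o)-f(o \mid v)}{k(k+1)} . \qedhere
\]
\end{proof}

Since $|G| \le 2k$, Lemmata~\ref{le:greedy} and~\ref{le:small} together imply
\[
	\frac{1}{4k} \le \frac{V}{2k} \le 16k^2s+2k\cdot 120k^5s \le 256k^6s < \frac{1}{4k} .
\]
This contradiction shows that~\eqref{eq:bad} is false. Thus, the output of Algorithm~\ref{alg:matroid} has value larger than
\[
	(1-1/e)V+ks \ge \left(1-\frac1e+\frac{1}{2000k^6}\right)V ,
\]
which completes the proof of Theorem~\ref{th:matroid}.

\section{Conclusion}

Under a cardinality constraint, $\Theta(n)$ queries are necessary and sufficient for every constant ratio up to and including the optimal one, unless $k$ is a large fraction of $n$. Under a matroid constraint, the optimal ratio can be reached with a number of queries that is nearly linear in $n$ and polynomial in the rank.

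We were unable to remove the dependence on the rank. In our algorithm it arises because the surplus is only $1/\mathrm{poly}(k)$, and $\Phi$ has to be estimated to within this accuracy. It would be interesting to know whether $\tilde{O}(n)$ queries give a ratio of $1-1/e$ for every rank, even for partition matroids. Another question is whether the guarantee of Theorem~\ref{th:cardinality} can be made to hold with high probability at the same cost.

\end{document}
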